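\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}

\title[Unirationality in every dimension]{Unirationality of Ueno--Campana type quotients in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The automorphism defining Ueno--Campana's threefold has age $3/4$. We prove that the quotient of a complex abelian variety of any dimension by a finite group generated by automorphisms of age at most $3/4$ is unirational, provided that there is no invariant $1$-form. It follows that a uniruled quotient by an irreducible linear group is unirational, with one explicit family of possible exceptions.
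\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a complex abelian variety, let $V$ be its tangent space at $0$, and let $G$ be a finite group of automorphisms of $A$ fixing $0$. If $g\in G$ has eigenvalues $e^{2\pi i r_j}$ on $V$, with $0\le r_j<1$, its \emph{age} is $\sum r_j$ and its \emph{type} is the list of the non-zero $r_j$. We put $\zeta_d=e^{2\pi i/d}$, $\omega=\zeta_3$ and $E_\tau=\CC/(\ZZ+\tau\ZZ)$.

Koll\'ar and Larsen \cite[Theorem 2]{KL} proved that $A/G$ is uniruled if and only if some $g\ne1$ has age less than $1$. Much less is known about unirationality. Answering a question of Ueno \cite{Ue} and Campana \cite{Ca}, Catanese, Oguiso and Truong \cite{COT} proved that $E_i^3/\mu_4$ is unirational, and Colliot-Th\'el\`ene \cite{CT} then showed that it is rational. The quotient $E_\omega^3/\mu_6$ is rational \cite{OT} and $E_\omega^4/\mu_6$ is unirational \cite{COV}; see \cite{Me} for conditional results in dimensions $4$ and $5$. In arbitrary dimension, groups generated by reflections are covered by Rains' proof \cite{Ra} of the Bernstein--Schwarzman conjecture.

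We show that the age $3/4$ of Ueno--Campana's automorphism is by itself sufficient.

\begin{theorem}\label{main1}
Assume that the elements of $G$ of age at most $3/4$ have no common non-zero fixed vector in $V$. Then $A/G$ is unirational.
\end{theorem}

So if $G$ is generated by elements of age at most $3/4$, then $A/G$ is unirational exactly when $V^G=0$. There is no restriction on $A$ or on its dimension, and $G$ need not be abelian or contain any reflection. For irreducible groups this comes close to the criterion of Koll\'ar and Larsen.

\begin{theorem}\label{main2}
Assume that $V$ is a sum of copies of one irreducible representation $U$ of $G$ and that $A/G$ is uniruled. Then $A/G$ is unirational, except possibly when all of the following hold: $A$ is isogenous to a power of $E_\omega$, $U$ is imprimitive, and every $g\neq 1$ of age less than $1$ has type $\frac16(1,1,1,1,1)$ or $\frac16(1,1,1,2)$.
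\end{theorem}

Neither conclusion can be strengthened to stable rationality. Indeed, for a transitive group $\Gamma\subset S_n$, both theorems apply to $(E_i^3)^n/(\mu_4\wr\Gamma)$. By \cite{CT} this variety is birational to $(\CC^3)^n/\Gamma$, which is not stably rational for the groups of Saltman \cite{Sa}.

To prove Theorem \ref{main1}, we pass to a subgroup of $G$ whose quotient is a tower of fibrations. The fibres are twisted forms of reflection quotients or of a short list of quotients of dimension at most $4$, and we prove that these forms are unirational over their fields of definition. The interpolations used for this are variants of the conic bundle of \cite{COT} and of the diagonal cubics of \cite{COV}. Rational curves on related twisted forms were found by Ulas \cite{Ul}.

One would like every rationally connected $A/G$ to be unirational. We do not prove this, nor Theorem \ref{main1} with ``less than $1$'' in place of ``at most $3/4$''. In particular, we cannot treat general twisted forms of $E_\omega^5/\mu_6$, or the cyclic quotient of type $\frac1{15}(1,2,4,7)$. The preprint \cite{Ma} claims that all rationally connected varieties are unirational. That problem is still treated as open in \cite{DJR}, and we make no use of the claim.

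\section{Proof of Theorem (\ref{main1})}

We fix a $G$-invariant Hermitian form on $V$. The \emph{support} of $g$ is $V_g=(g-1)V$, and the \emph{span} of a subset of $G$ is the sum of the supports of its elements. These spaces are tangent to abelian subvarieties. A \emph{reflection} is an element with one-dimensional support. For finite reflection groups we use the classification and notation of Shephard and Todd, writing $\ST_n$ for their group number $n$; see \cite{LT}. Equivariant isogenies do not affect unirationality, and we use them freely.

We call $g$ \emph{small} if its age is at most $3/4$. The hypothesis of the theorem says that the small elements span $V$. We call $g$ \emph{acute} if all $r_j<1/2$. An element which permutes $k\geq2$ summands of a direct sum cyclically has a coset of $\mu_k$ among its eigenvalues. Hence:

\smallskip\noindent
(I) \emph{An acute element which permutes the summands of a direct sum preserves each of them.}
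\smallskip

\noindent In particular, a nilpotent group generated by acute elements is abelian, because its irreducible representations are monomial.

\subsection*{Small automorphisms}

The representation $V\oplus\overline V$ is defined over $\QQ$. So the eigenvalues $\ne1$ of $g$ split into \emph{blocks}. A block is either a single $-1$, denoted $[2]$, or a set of representatives of the primitive $d$-th roots of unity modulo complex conjugation, with $d\ge3$. We denote by $[d]$ the block $\{\zeta_d^j : 0<j<d/2,\ (j,d)=1\}$. For example, $[6,6,3]$ is the type $\frac16(1,1,2)$.

\begin{lemma}\label{blocks}
The blocks of age at most $3/4$ are
$$\begin{array}{c|cccccccccc}
\text{block}&[2]&[3]&[4]&[5]&[6]&[8]&[10]&[12]&[14]&[18]\\ \hline
\text{age}&1/2&1/3&1/4&3/5&1/6&1/2&2/5&1/2&9/14&13/18
\end{array}$$
and $[3']=(\frac23)$, $[4']=(\frac34)$, $[8']=\frac18(1,5)$, $[12']=\frac1{12}(1,7)$. The only block of age $5/6$ is $(\frac56)$.
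\end{lemma}

\begin{proof}
For given $d\geq 3$, the block $[d]$ has the least age, say $s(d)$. The sum $\sum_{0<j<d/2}j/d$ equals $\frac d8-\frac1{8d}$ for odd $d$ and $\frac d8-\frac14$ for even $d$. M\"obius inversion gives $|s(d)-\varphi(d)/8|<1/8$. So a block of age at most $5/6$ has $\varphi(d)\le6$, and one inspects these values of $d$.
\end{proof}

\subsection*{Twisted quotients}

Let a finite group $T$ act on a variety $X$. A \emph{$T$-twist} of $X$ is the form of $X$ over a field $K\supset\CC$ defined by a continuous homomorphism $\Gal(\overline K/K)\to T$. Its unirationality is always meant over $K$. For abelian $T$, Kummer theory identifies these homomorphisms with $K^*\otimes T$. Hence they lift along every surjection of finite abelian groups.

\begin{lemma}\label{remove}
Let a finite group $H$ act on $A$, preserving an abelian subvariety $B$. Let $H_0$ be the kernel of the action on $A/B$, and let $N\subset H_0$ be normal in $H$. Put $\Gamma=H|_B/N|_B$, and let $\Gamma_0\subset\Gamma$ be the image of $H_0$. Assume that
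\begin{enumerate}
\item all $\Gamma$-twists of $B/N$ are unirational;
\item $\Gamma$ is abelian, or $\Gamma\to\Gamma/\Gamma_0$ splits.
\end{enumerate}
If $(A/B)/H$ is unirational, then so is $A/H$.
\end{lemma}

\begin{proof}
We may assume that $A=B\times A/B$. The generic fibre of $A/H\to(A/B)/H$ is a $(\Gamma/\Gamma_0)$-twist of $B/H_0$. By (2), the homomorphism defining it lifts to $\Gamma$. So the fibre is dominated by a $\Gamma$-twist of $B/N$.
\end{proof}

When (1) and (2) hold, we say that $B$ can be \emph{removed}.

\begin{lemma}\label{refl}
Let $N$ be an irreducible reflection group acting on an abelian variety $B$, and let $N$ be normal in a finite group $H$ of automorphisms fixing $0$. Then all $(H/N)$-twists of $B/N$ are unirational.
\end{lemma}

\begin{proof}
Replace the lattice of $B$ by the sum $\Lambda$ of its intersections with the supports of the reflections of $N$. This sublattice is $H$-stable, and $\Lambda\rtimes N$ is generated by affine reflections. The main theorem of \cite{Ra} says that the quotient by such an irreducible crystallographic group is a weighted projective space. So $B/N$ is a weighted projective space $\PP$, and it is smooth at the image $o$ of $0$.

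Let $\mathcal O(1)$ be the ample generator of the class group of $\PP$. It has a unique $(H/N)$-linearization which is trivial on the fibre at $o$. The generators of the polynomial ring $\bigoplus_d H^0(\PP,\mathcal O(d))$ can be chosen to span a representation of $H/N$. Thus $\PP$ is equivariantly dominated by a linear representation, whose twists are affine spaces by Hilbert's Theorem 90.
\end{proof}

Let $(B_d,\zeta_d)$ be an abelian variety with an automorphism whose eigenvalues form the block $[d]$, where $d\ge3$. It is unique up to isogeny. The group $T_d$ of roots of unity in $\QQ(\zeta_d)$ acts on it. We use two known results in characteristic $0$:
\begin{itemize}
\item a smooth cubic hypersurface of dimension at least $2$ with a $K$-point is unirational \cite{Ko};
\item a del Pezzo surface of degree $2$ which receives a non-constant morphism from $\PP^1_K$ is unirational \cite[Theorem 3.2]{STV}.
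\end{itemize}
The second one implies:

\smallskip\noindent
(II) \emph{If $R\in K[u]$ is separable of degree $4$ and has a root $u_0\in K$, then the surfaces $y^2=x^3+R(u)$ and $y^2=x^4+R(u)$ are unirational.}
\smallskip

\noindent Indeed, both are double planes branched along a smooth quartic, and both contain a $K$-rational curve over $u=u_0$.

\begin{proposition}\label{cyclic}
Let $B=\prod B_{d_j}$, $g=(\zeta_{d_j})_j$ and $T=\prod T_{d_j}$. All $T$-twists of $B/\langle g\rangle$ are unirational if the type of $g$ is one of
$$[4,4,4],\ [6,6,6],\ [12,4],\ [14],\ [18],\ [3,3],\ [5],\ [6,6,3],\ [8,4],\ [12,6].$$
The same holds for $[6,6,6,6]$ with $T=\mu_3^3\times\mu_6$. These statements remain true after deleting some of the factors.
\end{proposition}

\begin{proof}
The last assertion follows by projection. Let $C_m$ be the curve $y^2=x^m+1$, with automorphisms $\sigma(x,y)=(\zeta_mx,y)$ and $\iota(x,y)=(x,-y)$. The forms $x^{j-1}dx/y$, $0<j<m/2$, show that $B_m$ is a quotient of its Jacobian. So $P\mapsto P-\iota P$ gives a map $\alpha:C_m\to B_m$ whose image generates $B_m$, and which carries $\sigma$ to $\zeta_m$ and $\iota$ to $-1$.

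\smallskip
\emph{The first five types.} Let $m$ be the order of $g$, and let $a_1,a_2,a_3\in K^*$ define a $\mu_m^3$-twist of $C_m^3$. Take independent variables $x_j,\theta_j$ for $j=1,2,3$. Let
$q(\theta)=\lambda((\theta-\beta)^2-\delta)$
be the quadratic polynomial with $q(\theta_j)=a_jx_j^m$. Then the points
$$P_j=\bigl(a_j^{1/m}(\lambda\delta)^{-1/m}x_j,\ (\theta_j-\beta)\delta^{-1/2}\bigr)$$
form a generic point of $C_m^3$. Changing the roots of $\lambda\delta$ and $\delta$ moves this point by the diagonal group $\langle\sigma,\iota\rangle$. Hence all $\mu_m^3$-twists of $C_m^3/\langle\sigma,\iota\rangle$ are unirational.

Now map $C_m^3$ onto $B$. For $[4,4,4]$ and $[6,6,6]$ use $\alpha\times\alpha\times\alpha$. For $[14]$ and $[18]$ use $\sum\alpha(P_j)$. For $[12,4]$ use $\alpha(P_1)+\alpha(P_2)$ together with the image of $P_3$ under $C_{12}\to C_4\to B_4$, where the first map is $(x,y)\mapsto(x^3,y)$. In each case $\sigma$ becomes $g$, $\iota$ becomes $g^{m/2}$, and every $T$-twist comes from a $\mu_m^3$-twist.

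\smallskip
\emph{Types $[3,3]$ and $[5]$.} Let $n=3$ or $5$. The twist is dominated by the quotient of a product of two curves $y_j^2=x_j^n+a_j$ by the diagonal $\mu_n$. With $w=x_1/x_2$, this quotient is
$$y_1^2-a_1=w^n(y_2^2-a_2).$$
Over $K(\sqrt w)$ it is a conic with a rational point at infinity.

\smallskip
\emph{Type $[6,6,3]$.} The twisted factors are $y_j^2=x_j^3+a_j$. The invariant field of $g$ is generated by $X_1=x_1x_3$, $X_2=x_2x_3$, $w=y_1/y_2$ and $y_3$. They satisfy
$$X_1^3-w^2X_2^3=(a_2w^2-a_1)(y_3^2-a_3).$$
This is a smooth cubic surface over $K(w)$ with a rational point at infinity.

\smallskip
\emph{Type $[8,4]$.} Modulo $g$, only the second factor is twisted. The Jacobian of $C:y^2=x^5+x$ is isogenous to $B_8$. So it suffices to treat $(\mathrm{Sym}^2C\times C')/\mu_8$, where $C'$ is $y^2=x^4+a$. Here $\mu_8$ is the stabilizer of $t=1$ for the scaling action on the pairs of curves
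$$y^2=x^5+tx,\qquad y^2=x^4+at,$$
where $t$ has weight $8$, and $(x,y)$ has weights $(2,5)$ and $(2,4)$ respectively.

After a unique scaling, two general points of the first curve lie on a curve $y=x(x+u)$. Their $x$-coordinates give a factorization
$$x^4-x(x+u)^2+t=(x^2-px+q)(x^2-p'x+q').$$
Comparing coefficients gives $p'=1-p$, determines $q$ and $q'$, and yields
$$t=R(u):=-\frac{\bigl((u+p)^2-p^3\bigr)\bigl((u+p')^2-p'^3\bigr)}{(p-p')^2}.$$
Thus the quotient is the surface $y^2=x^4+aR(u)$ over $K(p)$. The polynomial $R$ is separable and has a root in $K(\sqrt p)$, so (II) applies.

\smallskip
\emph{Type $[12,6]$.} We argue in the same way with the curves $y^3=x^4+t$ and $y^2=x^3+at$. The weights are $12$ for $t$, and $(3,4)$ and $(4,6)$ for $(x,y)$. The Jacobian of the first curve has type $\frac1{12}(1,2,5)$, so the symmetric square of that curve dominates $B_{12}$. After scaling, two general points lie on a line $y=x+u$. From
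$$x^4-(x+u)^3+t=(x^2-px+q)(x^2-p'x+q')$$
we obtain, with $e=pp'=p(1-p)$,
$$t=R(u):=\frac{(2u+e)^3+u^3(9u+4e)}{4e-1}.$$
The numerator is a sum of coprime forms in $(u,e)$ of degrees $3$ and $4$. So it is irreducible, and $R$ is separable. Make the base change
$$r=\frac{1-s^2}4,\qquad p=\frac12+\frac{2r^2+2r-1}{2s}.$$
Then $e=-(r+2)u_0$ with $u_0=r^3/s^2$. Hence $2u_0+e=-ru_0$ and $9u_0+4e=r^3$, so $R(u_0)=0$. Thus (II) applies over $K(s)$.

\smallskip
\emph{Type $[6,6,6,6]$.} The twist parametrizes, up to scaling, the solutions of
$$y_j^2=x_j^3+c_j^2t\quad(j=1,2,3),\qquad y_4^2=x_4^3+at,$$
where $c_j,a\in K^*$ are given. A binary cubic $f$, its discriminant $\Delta$, its Hessian $\mathsf H$ and its cubic covariant $\mathsf G$ satisfy $\mathsf G^2=4\mathsf H^3-27\Delta f^2$. Therefore:

\smallskip\noindent
(III) \emph{If $f(\theta)=cz^3$, then $\bigl(\mathsf H(\theta)/z^2,\ \mathsf G(\theta)/2z^3\bigr)$ lies on $y^2=x^3+c^2t$, where $t=-27\Delta/4$.}
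\smallskip

\noindent The invariant $x^3/c^2t$ of this point is a non-constant function of the cross-ratio of $\theta$ with the roots of $f$.

Take independent variables $z_1,z_2,z_3,u$, and put
$$\theta_j=c_jz_j^3,\qquad M=\prod_j(\theta-\theta_j),\qquad f=\theta+uM.$$
A general pencil of binary cubics contains a member with a double root, and this member is equivalent to the cubic $\theta$. So the pair $(f,M)$ is generic up to scalars and $\mathrm{PGL}_2$. Hence the three points given by (III) are generic, and $t=R(u)$ is a separable quartic. Since $R(0)=0$, (II) applies to $y_4^2=x_4^3+aR(u)$ over $K(z_1,z_2,z_3)$.
\end{proof}

One non-abelian group needs a separate construction. We call $L\subset G$ \emph{exceptional} if $L\cong\ST_4$ and $L$ acts on its span as two copies of one reflection representation. The corresponding abelian subvariety is isogenous to $S\times S$, where $S=E_\omega^2$ carries that representation.

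\begin{proposition}\label{exceptional}
Let $\mu_6^2$ act by scalars on the two factors of $S\times S$. Then all $\mu_6^2$-twists of $(S\times S)/L$ are unirational.
\end{proposition}

\begin{proof}
For a monic separable cubic $f$, let $D_f$ be the curve $w^6=f(v)$. Let $S_f$ be the quotient of its Jacobian on which $\mu_6$ acts through faithful characters. The $1$-forms of $S_f$ pull back to $dv/w^5$ and $v\,dv/w^5$. So $\mu_6$ acts on $S_f$ by scalars, and the family $S_f$ is isotrivial.

Its monodromy is the reduced Burau representation of the braid group on three strands, at a primitive sixth root of unity (see \cite{Mc}). The image is generated by two non-commuting reflections of order $3$ satisfying the braid relation, so it is $\ST_4$. Thus, up to isogeny, the generic $S_f$ is an $L$-twist of $S$.

Let $\alpha_f:D_f\to S_f$ be induced by $P\mapsto 3P-D_\infty$, where $D_\infty$ is the sum of the three points at infinity. The function field of the image contains $v$, which is the ratio of the two forms, and $\mu_6$ acts faithfully on it. So $\alpha_f$ is birational onto its image. The cross-ratio of the four branch points of $D_f\to\PP^1$ varies with $f$. Hence the curves $\alpha_f(D_f)$ move in $S$ and cover a dense subset.

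Let $a_1=a_2$ and $a_3$ define the twist. Take independent variables $v_j,w_j$ for $j=1,2,3$, and let $f$ be the monic cubic with $f(v_j)=a_jw_j^6$. Then $f$ is generic, and the $P_j=(v_j,a_j^{1/6}w_j)$ are independent generic points of $D_f$. Therefore
$$\bigl(\alpha_f(P_1)+\alpha_f(P_2),\ \alpha_f(P_3)\bigr)$$
is a generic point of $S\times S$. It defines a dominant rational map from $\mathbb A^6_K$ to the twist.
\end{proof}

\subsection*{The choice of generators}

From now on the small elements of $G$ span $V$. By induction, we assume Theorem \ref{main1} in smaller dimension. Its hypothesis passes to every equivariant quotient of $A$.

\begin{lemma}\label{reduce}
We may assume that $G$ contains no reflection of order $3$, and that $G$ is generated and $V$ is spanned by the union of the following four sets:
\begin{itemize}
\item $\cC_1$, the elements of type $[5]$, $[14]$ or $[18]$;
\item $\cC_2$, the elements of type $[4,4]$, $[4,4,4]$, $[8]$, $[8,4]$, $[12,4]$ or $[12,6]$;
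\item $\cC_3$, the elements of type $[3,3]$, $[6,3]$, $[6,6,3]$ or $[6,6,6]$;
\item $\cC_4$, the elements of type $[6,6,6,6]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V'$ be the span of the reflections of $G$. Replace $G$ by the group generated by its reflections and by the small elements $h$ which act non-trivially on $V/V'$.

Such an $h$ has age at most $7/12$ on $V'$. If it were not acute there, it would have type $[2]$ on $V'$ and type $[4]$ or $[6]$ on $V/V'$. Then $h^2$ would be a reflection with support outside $V'$, which is absurd. So by (I), $G$ preserves the span of each irreducible factor $N$ of its reflection subgroup.

Let $B$ be the corresponding abelian subvariety. If condition (2) of Lemma \ref{remove} holds, then $B$ can be removed by Lemma \ref{refl}, and we are done. By \cite[Proposition 3.13]{BMM}, the normalizer of $N$ in the general linear group is cyclic modulo $\CC^*N$, with three exceptions. Outside these, $\Gamma$ is abelian. The exceptions are
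$$N=G(4,2,2),\quad G(2,2,4),\quad G(3,3,3),$$
with normalizers $\CC^*\ST_8$, $\CC^*\ST_{28}$ and $\CC^*\ST_{26}$.

The character field of $G$ on $T_0B$ is $\QQ$ or imaginary quadratic, so only scalars in $\mu_4$ or $\mu_6$ which lie in this field can occur. In the first two cases, $\Gamma$ therefore lies in $S_3\times\ZZ/2$ or $S_3\times\ZZ/3$, and each of its normal subgroups has a complement. In the third case, $\Gamma\subset\ST_{26}/N\cong\SL_2(3)$. If (2) fails, then $\Gamma$ is non-abelian and $\Gamma_0\ne1$, so $\Gamma_0$ contains the class of $-1$. As $\omega\in N$, the group $G$ then contains an element of type $[6,6,6]$ with support $T_0B$.

So we may assume that every reflection of $G$ has order $2$, and that its support lies in that of an element of type $[6,6,6]$. In particular this support is not tangent to a curve isogenous to $E_i$. By Lemma \ref{blocks}, the only small types which are compatible with this and are not in the four lists are
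$$[2],\quad [8'],\quad [12],\quad [12'],\quad [6,6],\quad [10],\quad [10,6,6].$$
Elements of type $[2]$ are not needed to span $V$. For the other six, the support is spanned by powers of type $[4,4]$, $[3,3]$ or $[5]$. Finally, replace $G$ by the group generated by the four sets.
\end{proof}

All these generators are acute. The variety $A$ is now isogenous to a product of powers of the simple abelian varieties
$$E_\omega,\quad E_i,\quad E_{\sqrt{-2}},\quad B_5,\quad B_{14},\quad B_{18},$$
since $B_{12}$ is isogenous to $E_i^2$ and $B_8$ to $E_{\sqrt{-2}}^2$. We may assume that $A$ is the product of its six isotypic parts, and that $\ZZ[\omega]$, $\ZZ[i]$ and $\ZZ[\sqrt{-2}]$ act by scalars on the first three. The next lemma is an arithmetic form of an argument of Blichfeldt.

\begin{lemma}\label{central}
Let $g$ be one of the generators. The orthogonal projectors onto its $\zeta_6$-eigenspace and onto its $[12]$-block commute with $G$.
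\end{lemma}

\begin{proof}
On the $E_\omega$-part, $g$ has eigenvalues among $1,\omega,\zeta_6$, and $\zeta_6-1$ and $\zeta_6-\omega$ are units. On the $E_i$-part, the block $[12]$ has polynomial $x^2-ix-1$, whose values at $1$ and $i$ are units. So each of the two projectors is an endomorphism $p$ of $A$.

Let $p'$ be a conjugate of $p$. On the lattice of $A$, the operator $pp'p$ has an integral characteristic polynomial with all roots in $[0,1]$. These roots must be $0$ or $1$, which means that $p$ and $p'$ commute. Now apply (I) to the joint eigenspaces of the conjugates of $p$.
\end{proof}

It follows that $\cC_4$ is central, and that elements of different sets $\cC_j$ commute.

\begin{lemma}\label{two}
Each of $\cC_1$ and $\cC_2$ contains a commuting subset with the same span.
\end{lemma}

\begin{proof}
The elements of $\cC_1$ act as reflections of order $d=5$, $14$ or $18$ in some $\GL_n(\QQ(\zeta_d))$. An irreducible group generated by such reflections has rank one or is $\ST_{16}$. The latter contains two reflections of order $5$ with orthogonal supports, and suitable powers of them have type $[5]$. This settles $\cC_1$.

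Let $H\subset G$ be a minimal subgroup such that $\cC_2\cap H$ has the same span as $\cC_2$. It is generated by $\cC_2\cap H$. We show that $H$ is abelian.

Suppose that $g\in\cC_2\cap H$ has a block $[12]$, carried by a plane $Y$, and that $H|_Y$ is not abelian. By (I), $H|_Y\subset\GL_2(\QQ(i))$ is primitive, so its projective image is $A_4$ or $S_4$. On $Y^\perp$ the element $g^4$ is central. Hence the normal subgroup $M$ generated by the commutators $[g^4,h]$, $h\in H$, has span $Y$.

Suppose that the image is $A_4$. Then $M$ maps onto the Klein group. Every element of $\cC_2\cap H$ is scalar on $Y$ or has type $[12]$ there. Conjugating by $M$, which does not change their supports, we can move all these elements into the preimage of one subgroup of order $3$ of $A_4$. This contradicts minimality.

So the image is $S_4$, and $M\cong\SL_2(3)$ contains the element $y$ acting on $Y$ as $-ig$. Then $gy^{-1}$ has the same support as $g$. It has type $[4,4,4]$, because the type $[4,4,6]$ would give a reflection of order $3$.

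We may therefore discard all such $g$. What remains is a conjugation-invariant set $\cS$ with the same span. It generates $H$, and $g^8$ is central in $H$ for every $g\in\cS$. Let $P$ be a Sylow $2$-subgroup of $H$, and let $Z$ be the centre of $H$. Every element of $\cS$ has a conjugate in $PZ$. It suffices to show that $\cS\cap PZ$ has the same span as $\cS$, for then $H=PZ$ is nilpotent, hence abelian.

Let $U$ be a non-trivial irreducible summand of one of the isotypic parts, and choose $g\in\cS\cap PZ$ acting non-trivially on $U$. We must show that $\cS\cap PZ$ fixes no non-zero vector of $U$. So assume that $g$ fixes one. Then the eigenvalues of $g|_U$ lie in $\{1,i\}$ or in $\{1,\zeta_8,\zeta_8^3\}$.

In the first case $g^2\equiv1 \pmod{1+i}$ on the lattice of the $E_i$-part, once the $[12]$-block of $g$, if any, is split off. In the second case $g^4\equiv1\pmod{\sqrt{-2}}$ on the lattice of the $E_{\sqrt{-2}}$-part. The kernels of these reductions are $2$-groups. Hence the involution $j$ of $U$ which is $1$ on $U^g$ and $-1$ on $(g-1)U$ lies in a normal $2$-subgroup $Q$ of $H|_U$. Note that $Q\subset P|_U$.

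By (I), every abelian normal subgroup of $H|_U$ is scalar. If $Q$ had class $c\ge3$, the term $\gamma_{c-1}(Q)$ of its lower central series would be abelian and not central. So $Q$ has class at most $2$, and its centre is scalar. Since $j$ is not scalar, some $x\in P$ satisfies $xjx^{-1}=-j$ on $U$. Then $g$ and $xgx^{-1}$ have no common non-zero fixed vector in $U$.
\end{proof}

The analogous statement for $\cC_3$ is false, and we need a weaker notion. A \emph{chain} consists of exceptional groups $L_1,\dots,L_s$ with pairwise orthogonal spans, followed by elements $g_1,\dots,g_r$, such that:
\begin{itemize}
\item the $g_j$ have order dividing $6$, and commute with each other and with all the $L_i$;
\item modulo the span of the $L_i$ and of $g_1,\dots,g_{j-1}$, the type of $g_j$ is $[2]$, $[3,3]$, $[6,6,3]$ or $[6,6,6]$, possibly with some blocks deleted.
\end{itemize}

\begin{proposition}\label{three}
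Let $\cC\subset\cC_3$ be invariant under conjugation by $H=\langle\cC\rangle$. Then $H$ contains a chain with the same span as $\cC$.
\end{proposition}

\begin{proof}
We use induction on $|\cC|$. We work inside the span of $\cC$, so that $H$ fixes no non-zero vector. If $H$ is abelian, then $\cC$ is a chain. Otherwise fix a non-central $g\in\cC$.

Let $\cC_g$ be the set of elements of $\cC$ commuting with $g$, and let $F=F(g)$ be their common fixed space. By induction, $\langle\cC_g\rangle$ contains a chain with span $F^\perp$. So assume that $F\neq0$.

For $k\in\cC$, let $p_k$ be the orthogonal projector onto the $\omega$-eigenspace of $k$, and let $W$ be the image of $p_g$. By Lemma \ref{central},
$$k=c_k\bigl(1+(\omega-1)p_k\bigr),$$
where the operator $c_k$ commutes with $G$. For a subspace $Y$, we write $-1_Y$ for the involution with support $Y$.

\smallskip
\emph{Step 1: two generators.} Let $k\in\cC$ and $L_k=\langle g,k\rangle$. As for any pair of orthogonal projectors, the space splits under $L_k$ into lines and irreducible planes. There are at most $\dim W\le2$ planes. Call their sum $\Pi_k$.

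On each plane, $g$ and $k$ are reflections of order $3$, and they generate $\ST_4$, $\ST_5$ or $\ST_{20}$. A Sylow $2$-subgroup of $[L_k,L_k]$ acts on each plane as the quaternion group. A group is not the union of two proper subgroups, so one of its elements has order $4$ on all the planes. Squaring it, we get
$$z_k:=-1_{\Pi_k}\in[L_k,L_k].$$

The cubes of elements of $\cC$ are central. So by Sylow's theorem and (I), if a subgroup contains $g$ and $k'\in\cC$, then some conjugate of $k'$ in that subgroup lies in $\cC_g$. We use this twice.

First, $k$ agrees on $\Pi_k^\perp$ with an element of $\cC_g$. Second, let $Y$ be a plane with group $\ST_5$ or $\ST_{20}$. This group contains the reflection $\omega g^{-1}|_Y$, which is the restriction of a conjugate $k'$ of $g$ or of $k$. Conjugation in $\langle g,k'\rangle$ does not change $k'|_Y$, so we may take $k'\in\cC_g$. Hence $Y\perp F$.

Since $z_k$ commutes with $g$, it preserves $F$. We obtain an orthogonal decomposition
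$$F=F^k\oplus F_k,$$
where $F^k$ is fixed by $L_k$, and $F_k=F\cap\Pi_k$ lies in the sum of the planes with group $\ST_4$.

The group $\ST_4$ has four reflections with eigenvalue $\omega$. Their projectors $r_1,\dots,r_4$ form a basis of the endomorphisms of the plane, and $\mathrm{tr}(r_ar_b)=1/3$ for $a\neq b$. In particular, two planes with group $\ST_4$ are isomorphic $L_k$-modules. So every non-zero vector of $F_k$ generates one such plane, and the $L_k$-module $Y_k$ generated by $F_k$ has dimension $2\dim F_k$. Computing in these planes gives:

\smallskip\noindent
(IV) \emph{If $y\in F(g)$ and $u=p_ky$, then $p_kp_gu=u/3$ and $(1-p_g)u\in F(g)$.}
\smallskip

\noindent This also holds with any conjugate of $g$ in place of $g$. Moreover, for every non-zero $y\in F$ there is a $k$ with $p_ky\ne0$, because $H$ does not fix $y$.

\smallskip
\emph{Step 2: if $F_h\neq0$, then every $f\in\cC_g$ preserves $Y_h$.} The operator $c_f$ fixes $F_h$ and commutes with $L_h$, so it fixes $Y_h$. Also $p_fF=0$ and $p_fW\subset W$. This settles the case $\dim Y_h=4$, where $Y_h=F_h\oplus W$.

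Let $\dim Y_h=2$. Choose $x\in L_h$ such that $g'=xgx^{-1}$ differs from $g$ on $Y_h$. Then $Y_h=F_h+xF_h$. For $y\in xF_h\subset F(g')$, the vector $u=p_fy$ lies in $W$. Write $u=u_1+u_2$ with $u_1\in W\cap Y_h$ and $u_2\in W\cap Y_h^\perp$.

We have $(1-p_{g'})u_1\in xF_h$. So by (IV), $(1-p_{g'})u_2$ lies in $F(g')\cap\Pi_h=xF_h$. It is orthogonal to $Y_h$, hence zero. Using (IV) again,
$$\tfrac13|u|^2=|p_{g'}u|^2=\tfrac13|u_1|^2+|u_2|^2.$$
Thus $u_2=0$, as required.

\smallskip
\emph{Step 3: if $F_h\neq0$ and $F^h\ne0$, then $\Pi_h$ is a single plane, and $p_kF^h\perp \Pi_h$ for all $k\in\cC$.} Let $y\in F^h$ and $u=p_ky\ne0$. The vector $y$ lies in $F(g')$ for every conjugate $g'$ of $g$ in $L_h$. So (IV) gives $p_kp_{g'}u=u/3$ for all these $g'$.

Suppose that there are two planes. Then the average of the $p_{g'}$ is $(1-z_h)/4$, and so $p_kz_hu=-u/3$. For $k'=z_hkz_h$ we get $p_kp_{k'}u=u/9$. Hence $kk'^{-1}$ has trace $-2/3$ on the plane spanned by $u$ and $p_{k'}u$. This is impossible for an element of finite order.

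So there is one plane, and all the $g'$ agree on its orthogonal complement. Let $u_1$ be the component of $u$ in this plane. Then $|r_au_1|$ does not depend on $a$. Thus the operator $u_1u_1^*$ is scalar, and $u_1=0$.

\smallskip
\emph{Step 4: the case where $F_h\ne0$ and $\Pi_h$ is a single plane for some $h$.} By Step 2, $z_h$ commutes with $\cC_g$, and it acts on $F$ as a reflection. If $F=F_h$, we append $z_h$ to the chain of $\cC_g$.

Otherwise choose $k$ with $p_kF^h\neq0$. If $F_k=F$, then $\dim F=2$ and $\Pi_k=F\oplus W\supset\Pi_h$. If $F_k\ne F$, then by Step 3, $\Pi_k$ is a plane orthogonal to $\Pi_h$. In this case a non-zero $y\in F^h\cap F^k$ would give a non-zero vector $p_{k'}y$ orthogonal to $\Pi_h\oplus\Pi_k\supset W$, contrary to (IV). So $F=F_h\oplus F_k$. In both cases $z_k$ commutes with $\cC_g$ and with $z_h$, and we append $z_h,z_k$.

From now on we may assume that $F_h\ne0$ implies that $\Pi_h$ consists of two planes. Then $F_h=F$ by Step 3, and $g$ and $h$ have type $[3,3]$. Fix such an $h$.

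\smallskip
\emph{Step 5: the case $\dim F=2$.} Here $L_h$ is exceptional, with span $Y_h=F\oplus W$. Let $f\in\cC_g$. If $p_f$ had rank one on $W$, then some conjugate $h'$ of $f$ under $L_h$ would have $\dim F_{h'}=1$, which is excluded. So $f=g$, or $f$ is trivial on $Y_h$. We add $L_h$ to a chain for $\cC_g\setminus\{g\}$.

\smallskip
\emph{Step 6: the case $\dim F=1$.} Write $\Pi_h=Y\oplus Y'$, orthogonally, with $Y=Y_h$. The set $\cC_g\cup\{h\}$ has the same span as $\cC$, so by induction we may assume that it generates $H$. By Step 2, $H$ preserves $Y$ and acts on it as $\ST_4$.

Let $N$ be the normal closure of $g$ in $H$. Its span is $Y\oplus U$ with $U\perp Y$ and $U\supset Y'$. The group $N|_U$ is generated by reflections of order $3$, and it is irreducible by (I).

If $\dim U=2$, then $z_h$ is central in $H$, and we append it to the chain of $\cC_g$. If $-1_Y\in H$, we append that element instead. So assume that $\dim U\ge3$ and $-1_Y\notin H$. Then $-1_{Y'}\notin H$, and $N|_U$ is $\ST_{25}$ or $\ST_{32}$.

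For $\ST_{32}=\mu_3\times\mathrm{Sp}_4(3)$, the last term of the derived series of $N$ would be trivial on $Y$ and equal to $\mathrm{Sp}_4(3)$ on $U$. It would then contain $-1_{Y'}$. So $N|_U=\ST_{25}=3^{1+2}\rtimes\SL_2(3)$, and $\dim U=3$. The fourth derived subgroup of $N$ contains the element $c$ which acts as $\omega$ on $U$ and trivially on $U^\perp$.

Suppose that some $k\in\cC$ is non-scalar on exactly one of $Y$ and $U$. For a suitable conjugate $g'$ of $g$, the group $\langle g',k\rangle$ then has exactly one plane. Step 1 gives an involution in $N$ which is either $-1_Y$ or has support in $U$. All involutions of $\ST_{25}$ are conjugate, so in the second case $-1_{Y'}\in N$. Both cases are excluded.

Hence each $k\in\cC$ either has support in $Y\oplus U$ or is scalar on both $Y$ and $U$. Take a chain for the elements of the second kind, and append $g,c,z_h$. Modulo the preceding supports, these have types $[3,3]$, $[3,3]$ and $[2]$, possibly with blocks deleted, and together they span $Y\oplus U$.
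\end{proof}

We can now assemble the tower.

\begin{proof}[End of the proof of Theorem \ref{main1}]
Let $H$ be generated by a chain for $\cC_3$, by the commuting subsets of Lemma \ref{two}, and by $\cC_4$. Apart from the elements of the exceptional groups $L_i$, all these generators are central in $H$. We apply Lemma \ref{remove} repeatedly, each time with abelian $\Gamma$.

First we remove the spans of the $L_i$. On such a span $S\times S$, the other generators act through commuting elements of order dividing $6$ in the centralizer $\GL_2(\QQ(\omega))$ of $L_i$. After an isogeny they lie in $\mu_6^2$, so Proposition \ref{exceptional} applies.

Next we remove, one after another, the remaining parts of the supports of the elements of the chain, and then those of the chosen elements of $\cC_2$ and $\cC_1$. In $\cC_2$ we take the elements with a block $[12]$ first. At each stage $H$ acts on the piece through the group $T$ of Proposition \ref{cyclic}, up to isogeny, for the following reasons.
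\begin{itemize}
\item On the $E_\omega$-part the generators commute and have eigenvalues in $\mu_6$.
\item On a block $[d]$ of multiplicity one, the centralizer is $\QQ(\zeta_d)^*$.
\item When a repeated block $[4]$ is reached, all blocks $[12]$ have been removed. So the generators have eigenvalues in $\mu_4$ on the remaining $E_i$-part.
\end{itemize}
Thus Proposition \ref{cyclic} applies, or Lemma \ref{refl} in the case of type $[2]$.

What is left is a quotient of $A$ spanned by $\cC_4$. If its dimension is smaller than that of $A$, we conclude by induction. Otherwise we may assume that $A=E_\omega^n$, that each $f\in\cC_4$ acts as $\zeta_6$ on a set $I_f$ of four coordinates, and that these sets cover all the coordinates.

Choose a maximal sequence $f_1,\dots,f_r$ in $\cC_4$ such that each $I_{f_j}$ meets the union of its predecessors in at most one coordinate. Let $H'$ be generated by the $f_j$ and by all $f^2$ with $f\in\cC_4$. We remove the supports of $f_r,f_{r-1},\dots,f_1$, in this order. When $f_j$ is reached, the $f_k$ with $k>j$ act trivially on what is left. So modulo $f_j$, the group $H'$ acts on the remaining coordinates of $I_{f_j}$ through $\mu_3^3\times\mu_6$, and Proposition \ref{cyclic} applies.

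By maximality, every $I_f$ now has at most two coordinates left. We remove these using $f^2$, which has type $[3,3]$ or $[3]$ on them. Hence $A/H'$ is unirational, and so is $A/G$.
\end{proof}

\section{Proof of Theorem (\ref{main2})}

A non-trivial normal subgroup of $G$ fixes no non-zero vector of $V$. So if $G$ contains a small element $\ne1$, Theorem \ref{main1} applies. Assume that it contains none. By \cite[Theorem 2]{KL} there are elements $\ne1$ of age less than $1$. Let $g$ be any one of them.

Since $V\oplus\overline V$ is rational, the character field of $U$ is $\QQ$ or imaginary quadratic. It contains the root of unity $\det g$, and $3/4<\mathrm{age}(g)<1$. Hence $g$ has age $5/6$, the field is $\QQ(\omega)$, and $A$ is isogenous to a power of $E_\omega$.

The eigenvalues of $g$ are stable under $\Gal(\overline\QQ/\QQ(\omega))$. By Lemma \ref{blocks}, the type of $g$ is one of
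$$(\tfrac56),\ [2,3],\ [3',6],\ [3,3,6],\ [12',6],\ [2,6,6],\ [6,6,6,3],\ [6,6,6,6,6].$$
In the first four cases $g^3$ is small and $\ne1$, and in the next two the same is true of $g^2$. Only the two types in the statement remain.

Suppose now that $U$ is primitive. As in Lemma \ref{central}, the conjugates of the projector onto the $\zeta_6$-eigenspace of $g$ commute. By primitivity this projector is the identity. So $\dim A=5$ and $g=\zeta_6$, and it remains to treat $E_\omega^5/\mu_6$.

Take independent variables $\theta_1,\dots,\theta_5$ and put $M=\prod(\theta-\theta_j)$. Consider the smooth cubic threefold
$$\sum_{j=1}^5\frac{z_j^3}{M'(\theta_j)}=0$$
over $\CC(\theta_1,\dots,\theta_5)$. It contains the point $(1:1:1:1:1)$, so it is unirational by \cite{Ko}. By Lagrange interpolation, its equation says that $z_j^3=f(\theta_j)$ for a polynomial $f$ of degree at most $3$, and every such $f$ occurs. So (III) gives a dominant rational map from its total space to $E_\omega^5/\mu_6$. This proves Theorem \ref{main2}. \qed

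\end{document}
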